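\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lm}[theorem]{LEMMA}
\newtheorem{cl}[theorem]{COROLLARY}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\ep}{\epsilon}
\newcommand{\Per}{{\rm Per}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\def\d{\,{\rm d}}

\begin{document}

\title{\bf The critical dimension for uniqueness of fronts at phase boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimensions in which the fronts of a binary fluid with a finite range interaction are unique. At every temperature below the critical one, all monotone fronts in $\R^d$ are planar if and only if $d\le 8$, and all non constant ground states are planar if and only if $d\le 7$. No periodicity or uniformity at infinity is assumed. The results also hold for single component non local free energies, for which one dimensional symmetry of this kind was known in the plane.
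\end{abstract}

\centerline{Mathematics Subject Classification Numbers: 45G15, 49Q05, 82B26}

\section{Introduction}

\subsection{The variational problem}

We study the boundary between the two phases of a fluid in which particles of different species repel each other through a potential $J$. Throughout, $J$ is a bounded, non negative, radial function on $\R^d$ that is bounded away from zero near the origin and has compact support. We choose units in which $\int J=1$ and $J=0$ outside the unit ball $B_1$. At a critical point of the free energy, the densities $m$ and $n$ of the two species satisfy
\begin{equation}\label{binary}
\ln m+\beta J*n=\mu\ ,\qquad \ln n+\beta J*m=\mu\ .
\end{equation}
For $\beta>\beta_c=e^{1-\mu}$ there are two pure phases, $(\rho^-,\rho^+)$ and $(\rho^+,\rho^-)$, with $\rho^-<\rho^+$.

It is convenient to work in a slightly more general setting. Vectors in $\R^2$ are ordered componentwise and measured in the maximum norm, a scalar added to a vector is added to both components, and $i'=3-i$. Let $a<b$ in $\R^2$, and consider a local free energy
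$$f(p)=\Phi_1(p_1)+\Phi_2(p_2)-p_1p_2\ .$$
We always assume the following.

\medskip
\noindent{\bf (F)} {\it $\Phi_i$ is smooth and $\Phi_i''>0$ on $[a_i,b_i]$. On the rectangle $[a,b]$, $f$ is strictly positive except at $a$ and $b$, where $f=0$, $\nabla f=0$ and $D^2f>0$.}
\medskip

\noindent We extend $\Phi_i$ to $\R$ with $\Phi_i''$ between two positive constants. For the counterexamples, and only there, we also use the symmetry between the phases. Let $\iota(p_1,p_2)=(-p_2,-p_1)$.

\medskip
\noindent{\bf (S)} {\it $\Phi_2(t)=\Phi_1(-t)$ and $b=\iota a$.}
\medskip

A {\it profile} is a measurable map $u:\R^d\to[a,b]$. Its excess free energy in a set $\Omega$ is
$$\G(u;\Omega)=\frac12\int_\Omega\int_{\R^d}J(x-y)\big[f(u_1(x),u_2(y))+f(u_1(y),u_2(x))\big]\d y\d x\ .$$
A {\it solution} is a profile that satisfies everywhere the Euler--Lagrange equation
\begin{equation}\label{el}
\E_i(u):=\Phi_i'(u_i)-J*u_{i'}=0\ ,\qquad i=1,2\ .
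\end{equation}
A {\it ground state} is a solution $u$ such that $\G(u;B_{R+1})\le\G(v;B_{R+1})$ for every $R$ and every profile $v$ equal to $u$ outside $B_R$. A {\it monotone front} is a solution that is nondecreasing in $x_d$ and satisfies
\begin{equation}\label{limits}
\lim_{x_d\to-\infty}u(x',x_d)=a\ ,\qquad \lim_{x_d\to+\infty}u(x',x_d)=b\qquad\text{for each }x'\in\R^{d-1}\ .
\end{equation}
Up to translation, there is exactly one monotone front $U(x_d)$ that depends on $x_d$ alone. We call $u$ {\it planar} if $u(x)=U(\nu\cdot x-s_0)$ for some unit vector $\nu$ and some $s_0\in\R$.

The binary fluid is the case $u=(m,-n)$ with
$$\beta f=m\ln m+n\ln n+\beta mn-(\mu+1)(m+n)-{\rm const}\ .$$
It satisfies (F) and (S) for every $\beta>\beta_c$. Indeed, at a critical point of $f$ with $2s=\ln(m/n)\ne0$, one has $\beta^2mn=(s/\sinh s)^2<1$ and $\mu+\ln\beta=\ln(s/\sinh s)+s\coth s$. The last expression increases from $1$ to $\infty$ with $|s|$. So there are just two such points, and both are nondegenerate minima. The critical point with $m=n$ has $\beta m>1$ and is a saddle.

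The single component functional $\int F(m)+\frac12\iint J(x-y)(m(x)-m(y))^2$ is the case $u=(m,m)$, $\Phi_i(t)=\frac12(t^2+F(t))$. Here (F) holds if $F$ is a smooth double well potential with nondegenerate wells and $F''>-2$, and (S) holds if $F$ is even. An example is $F(m)=\frac14(m^2-1)^2$. Our question is:

\medskip
\noindent$\bullet$ {\it In which dimensions is every monotone front, or every non constant ground state, planar?}

\subsection{Minimal surfaces and uniqueness of fronts}

For one component on the line, existence and uniqueness of the front go back to De Masi, Orlandi, Presutti and Triolo \cite{dopt}; see also Alberti and Bellettini \cite{ab1}. Carlen, Carvalho, Esposito, Lebowitz and Marra \cite{CCELM} used displacement convexity to prove that the monotone front of the binary fluid on the line is unique up to translation. They also showed that a single component monotone front in $\R^d$ is planar if it is periodic in $x'$.

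Without periodicity, the question is a non local form of a conjecture of De Giorgi. Hamel, Ros-Oton, Sire and Valdinoci \cite{hrsv} proved that monotone solutions of scalar equations with kernels of finite range are one dimensional when $d=2$, without assuming (\ref{limits}). They left higher dimensions as an open problem. Fazly \cite{faz} treated a class of systems, again for $d=2$.

Much more is known for the local Allen--Cahn equation. After the cases $d=2,3$ had been settled in \cite{gg,ac}, Savin \cite{sav} proved that minimizers are planar for $d\le7$ and monotone fronts for $d\le8$; other proofs are in \cite{wang,sav2}. Counterexamples in the remaining dimensions are due to del Pino, Kowalczyk and Wei \cite{dkw}, and to Liu, Wang and Wei \cite{lww}, who built on \cite{pw}. Recent preprints remove (\ref{limits}) for that equation when $d=4$ \cite{cffs,llw} and when $d\le 8$ \cite{oai}. Flatness theorems for fractional operators are proved in \cite{sav3,dsv}. None of these results covers an integrable kernel.

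We answer the question in every dimension $d\ge2$, in Theorems \ref{main}, \ref{eight} and \ref{nine}:

\medskip
\noindent$\bullet$ {\it Under {\rm (F)} and {\rm (S)}, and in particular for the binary fluid at every $\beta>\beta_c$, all monotone fronts are planar if and only if $d\le8$, and all non constant ground states are planar if and only if $d\le7$.}
\medskip

When the limits (\ref{limits}) are uniform, uniqueness holds in every dimension without monotonicity. For $d=1$, this removes the monotonicity hypothesis from the main theorem of \cite{CCELM}. In the physical dimension $d=3$ we can instead drop (\ref{limits}); see Theorem \ref{three}. We do not decide whether (\ref{limits}) can be dropped for $4\le d\le8$.

Several ideas in the proof are borrowed. The sharp interface limit of Section \ref{sharp} is a two component version of the result of \cite{ab2}, with a density estimate in the spirit of \cite{cc}. As in \cite{sav,sav2}, we test the interface with bent planar fronts. We need no Harnack inequality for level sets, because we blow up at a nearly worst point and scale, as in Simon's proof of the Schauder estimates \cite{sim2}. The sliding method is used as in \cite{bhm}. The counterexamples are built around the Simons cone, with explicit barriers related to those of \cite{dpp}. The continuity argument in $\R^9$ follows Jerison and Monneau \cite{jm} and Simon \cite{sim1}. Most of the work there is to prove that the resulting solution satisfies (\ref{limits}).

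Below, $c$ and $C$ are positive constants that may change from line to line. In arguments by contradiction we pass to subsequences freely, and often omit the index.

\section{Comparison principles and the planar front}

\subsection{Comparison near the pure phases}

If a profile satisfies (\ref{el}) in a set $D$, then $u_i=(\Phi_i')^{-1}(J*u_{i'})$ has a fixed modulus of continuity on $D$. Solutions in all of $\R^d$ have uniformly bounded derivatives of every order. To see this, split $J$ into a smooth function and a function of small $L^1$ norm, take difference quotients in (\ref{el}), and absorb the small term. Then repeat with the differentiated equation.

We also have a {\it strong maximum principle}. Let $u\le v$ satisfy (\ref{el}) in a closed convex set $D$ with non empty interior. If $u_i(x)=v_i(x)$ at some $x\in D$, then $J*(v-u)_{i'}(x)=0$. By iteration, $u=v$ on $D$ and almost everywhere in a neighborhood of $D$. In the same way, a continuous solution $h\ge0$ of the linearized equation
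$$(\LL_uh)_i:=\Phi_i''(u_i)h_i-J*h_{i'}=0$$
is either zero or strictly positive. If $\LL_uh=0$ and $k_i=\zeta_ih_i$, with $\zeta_i$ bounded and of compact support, then expanding the square gives
\begin{equation}\label{form}
\langle k,\LL_uk\rangle=\iint J(x-y)h_1(x)h_2(y)\big(\zeta_1(x)-\zeta_2(y)\big)^2\d x\d y\ .
\end{equation}

Let $\alpha_i$ be the minimum of $\Phi_i''$ on $[a_i-\ep_0,a_i+\ep_0]$. By (F), we can fix $\ep_0>0$ so that $\alpha_1\alpha_2>1$, so that the same holds at $b$, and so that $8\ep_0<b_i-a_i$. The {\it phases} and the {\it interface} of a solution $u$ are
$$P^-=\{u<a+\ep_0\}\ ,\qquad P^+=\{u>b-\ep_0\}\ ,\qquad \Sigma=\R^d\setminus(P^+\cup P^-)\ .$$
A connected set that avoids $\Sigma$ lies in one phase.

\begin{lm}\label{tail}
There is a $\theta<1$ with the following property. Let $u,w$ take values in $[a-\ep_0,b+\ep_0]$, let $h=(u-w)^+$, and let $\eta\ge0$. Suppose that at each point of $B_1(x)$, either $\E(u)\le\E(w)+\eta$ or $u\le w+\eta$. If $u\le a+\ep_0$ on $B_1(x)$, or if $w\ge b-\ep_0$ on $B_1(x)$, then
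$$|h(x)|\le\theta\sup_{B_2(x)}|h|+C\eta\ .$$
\end{lm}

\pf In the first case, wherever $h_i>0$ in $B_1(x)$, both $u_i$ and $w_i$ are within $\ep_0$ of $a_i$. Hence $\alpha_ih_i\le J*h_{i'}+C\eta$ on $B_1(x)$. Apply this twice. The second case is the same. \qed
\medskip

Iterating the lemma, with one of the two functions constant, shows that every solution satisfies
\begin{equation}\label{decay}
|u-a|\le Ce^{-c\,\dist(x,\Sigma)}\ \text{ in }P^-\ ,\qquad |u-b|\le Ce^{-c\,\dist(x,\Sigma)}\ \text{ in }P^+\ .
\end{equation}
In particular, $\Sigma\neq\emptyset$ unless $u\equiv a$ or $u\equiv b$. Taking the supremum over $x$ in the lemma gives:

\begin{cl}\label{comp}
Let $u,v$ be solutions. Suppose that for every $x$ we have $u(x)\le v(x)$, or $B_1(x)\subset P^-(u)$, or $B_1(x)\subset P^+(v)$. Then $u\le v$.
\end{cl}

\subsection{The problem in a bounded domain}

Let $D$ be a compact convex set with non empty interior, and let $g$ be a profile. The free energy has a minimizer among profiles equal to $g$ outside $D$, since $\Phi_i$ is convex and the interaction term is weakly continuous. For fixed $u_{i'}$, the function $u_i$ minimizes $\int_D[\Phi_i(u_i)-u_iJ*u_{i'}]$, and $\Phi_i'(a_i)\le J*u_{i'}\le\Phi_i'(b_i)$. Hence a representative of the minimizer satisfies (\ref{el}) everywhere in $D$.

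\begin{lm}\label{dir}
{\rm (i)} Let $D=\{|x'|\le R,\ |x_d|\le H\}$. Let $g$ be nondecreasing in $x_d$, with $g=a$ for $x_d<-H$ and $g=b$ for $x_d>H$. Then exactly one profile equals $g$ outside $D$ and satisfies (\ref{el}) in $D$. It is nondecreasing in $x_d$.

{\rm (ii)} Every monotone front is a ground state.
\end{lm}

\pf (i) Let $u,v$ be two such profiles. By the strong maximum principle, $a<u,v<b$ in $D$. For $0<t\le2H$, let $h_t=v(\cdot+te_d)-u$ and $D_t=D\cap(D-te_d)$. Then $h_t\ge0$ outside $D_t$. If $h_t\ge0$ almost everywhere, as is the case for $t=2H$, then $h_t>0$ on $D_t$. Indeed, $h_t\ge0$ on $D_t$ by the equation, and a zero would propagate to points just above $D_t$, where $h_t=b-u>0$. Since the minimum of $h_t$ over $D_t$ is continuous in $t$, we get $h_t\ge0$ for all $t>0$. This gives both assertions.

(ii) Let $u$ be the front, and let $v$ be a minimizer in a closed ball $D$ with data $u$. Then $a<v<b$ on $D$, so $u(\cdot+te_d)\ge v$ for large $t$. Decrease $t$. A first contact in $D$ at some $t>0$ would give $u(\cdot+te_d)=u$ somewhere outside $D$, and hence everywhere, contradicting (\ref{limits}). So $u\ge v$, and likewise $u\le v$. \qed

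\subsection{The planar front}

Let $\bar J$ be the one dimensional marginal of $J$. For the binary fluid, the next lemma is essentially contained in \cite{CCELM}.

\begin{lm}\label{front}
There is a monotone front $U$ that depends on one variable, and it is unique up to translation. Moreover, $U'>0$, and all derivatives of $U$ decay exponentially.
\end{lm}

\pf Use Lemma \ref{dir}(i) on $[-H,H]\subset\R$, with the kernel $\bar J$. The minimizers are monotone, and their free energy is at most that of a step function. Translate them so that $u_1-\frac12(a_1+b_1)$ changes sign at $0$, and let $H\to\infty$. The limit $U$ is monotone with finite free energy, so it goes from $a$ to $b$. It satisfies (\ref{el}) on $\R$, or else on a half line outside of which it is constant.

Suppose that the half line is $(s_0,\infty)$; the other case is the same. Since $\bar J$ is even and $f(a)=f(b)$,
$$\sum_i\int\bar J*U_{i'}\d U_i=b_1b_2-a_1a_2=\sum_i\big[\Phi_i(b_i)-\Phi_i(a_i)\big]\ .$$
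By (\ref{el}) and the strict convexity of $\Phi_i$, the left side would exceed the right side if $U$ had a jump at $s_0$. So $U(s_0+)=a$, and the strong maximum principle gives $U\equiv a$, a contradiction.

The strong maximum principle also gives $U'>0$, and the decay follows from (\ref{decay}) by interpolation. If $V$ is another such front, then $V\le U(\cdot+t)$ for large $t$ by Corollary \ref{comp}. Take the least such $t$. If the inequality were strict, it would persist on a large compact interval for a slightly smaller $t$, and then on $\R$ by Corollary \ref{comp}. Hence $V=U(\cdot+t)$. \qed

\section{The sharp interface limit}\label{sharp}

Let $d\ge2$. For a set $A$, let $\chi_A$ be the profile equal to $b$ on $A$ and to $a$ elsewhere. We call $A$ {\it minimal} if it minimizes the perimeter under compactly supported perturbations, and we normalize it so that $\partial A$ is the support of its perimeter measure.

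We use the following classical facts \cite{giusti}, for minimal sets with $0\in\partial A$. The tangent cones at $0$ and at infinity are minimal. If their densities agree, then $A$ is a cone. If a tangent cone at infinity is a half space, then so is $A$. A minimal cone is a half space in each of these cases: $d\le7$; its boundary lies in a half space; its boundary lies, in $B_1$, within a certain distance $\delta_0(d)>0$ of a hyperplane. For $d=8$, minimal cones are smooth away from the origin.

\begin{theorem}\label{blow}
Let $u_k$ be ground states, and let $R_k\to\infty$. Along a subsequence, $u_k(R_k\,\cdot)\to\chi_A$ in $L^1_{\rm loc}$, where $A$ is minimal. Each compact subset of the interior of $A$ is eventually contained in $P^+(u_k)/R_k$, and each compact subset of the exterior in $P^-(u_k)/R_k$.
\end{theorem}

\pf {\it Compactness.} Tile $\R^d$ with cubes so small that $J(x-y)\ge c$ whenever $x$ and $y$ lie in equal or adjacent cubes $I,I'$. Let $s$ be the fraction of $I$ on which $u_1$ is closer to $b_1$ than to $a_1$, and define $t$ likewise for $u_2$ on $I'$. We have $f\ge c\,\dist(\cdot,\{a,b\})^2$ and $s(1-t)+t(1-s)\ge\frac12\min\{s+t,2-s-t\}$. Hence
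$$\int_I\int_{I'}f(u_1(x),u_2(y))\d y\d x\ge c\min_{p\in\{a,b\}}\Big(\int_I|u_1-p_1|^2+\int_{I'}|u_2-p_2|^2\Big)\ .$$
Label $I$ by a minimizing $p$ for $I'=I$, and let $A(u)$ be the union of the cubes labelled $b$. If adjacent cubes $I,I'$ have different labels, one of the pairs $(I,I)$, $(I,I')$, $(I',I')$ contributes at least $c$ to the free energy. Thus
\begin{equation}\label{coarse}
\Per(A(u);B_R)+\int_{B_R}|u-\chi_{A(u)}|^2\le C\,\G(u;B_{R+2})\ .
\end{equation}
Now let $u$ be a ground state and $R\ge3$. Replace $u$ by $p\in\{a,b\}$ in $B_S$, and average over $R\le S\le2R-2$. This gives
\begin{equation}\label{cacc}
\G(u;B_R)\le\frac CR\int_{B_{2R}}|u-p|^2\le CR^{d-1}\ .
\end{equation}
Compactness follows from (\ref{coarse}) and (\ref{cacc}).

{\it Convergence of the phases.} Let $e(R)=R^{1-d}\G(u;B_R(x))$. By (\ref{coarse}), (\ref{cacc}) and the relative isoperimetric inequality,
$$e(R)\le C\,e(3R)\big(R^{-1}+e(3R)^{1/(d-1)}\big)\ .$$
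So there is an $R_0$ such that, for small $\delta$ and $R\ge R_0$, $e(3R)\le\delta$ implies $e(R)\le\delta$. If $x\in\Sigma$, then $\G(u;B_3(x))\ge c$ by (\ref{coarse}) and the Lipschitz bound on $u$. Therefore $e(R)\ge c$ for all $R\ge R_0$. On the other hand, by (\ref{cacc}), the rescaled free energy tends to zero locally in any open set where $u_k(R_k\,\cdot)$ tends to $a$ or to $b$. This proves the last assertion of the theorem.

{\it Minimality.} Let $u$ be a ground state, $v$ a profile, and $S_2\ge S_1+4$. Replacing $u$ by $v$ in $B_S$ and averaging over $S$, we get, since $f$ is Lipschitz,
\begin{equation}\label{glue}
\G(u;B_{S_1})\le\G(v;B_{S_2})+\frac C{S_2-S_1}\int_{B_{S_2}\setminus B_{S_1}}|u-v|\ .
\end{equation}
Let $\sigma>0$ be the free energy of $U$ per unit area, and let $\mathfrak e$ be the weak limit of the measures $\Omega\mapsto R_k^{1-d}\G(u_k;R_k\Omega)$. Let $x$ be in the reduced boundary of $A$, with tangent half space $A_x$. Apply (\ref{glue}) with a planar front as the ground state and with $v=u_k$. For $s<t$, this yields
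$$\sigma\Per(A_x;B_s(x))\le\mathfrak e(\overline{B_t(x)})+\frac C{t-s}\big|(A\Delta A_x)\cap B_t(x)\big|\ .$$
Letting $t\to0$ with $s/t$ fixed, and then $s/t\to1$, we find $\mathfrak e\ge\sigma\Per(A;\cdot)$.

Next let $A'$ be a smooth set, and apply (\ref{glue}) with $u=u_k$ and $v=U(\phi)$, where $\phi$ is the signed distance to $\partial(R_kA')$, positive inside. By the coarea formula and Lemma \ref{front},
$$\sigma\Per(A;B_s)\le\mathfrak e(B_s)\le\sigma\Per(A';\overline{B_t})+\frac C{t-s}\big|(A\Delta A')\cap(B_t\setminus B_s)\big|\ .$$
Let $A'$ approximate, in $L^1$ and in perimeter, any set that differs from $A$ in a compact subset of $B_s$, and then let $t\downarrow s$. This shows that $A$ is minimal. \qed

\section{Bent fronts as barriers}\label{bent}

For an open set $A$, let $\phi=\phi_A$ be the signed distance to $\partial A$, positive in $A$. Define
$$q_i(s)=\frac12\int J(\xi)\,\xi_1^2\,U_{i'}'(s+\xi_d)\d\xi>0\ .$$
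Since $J$ is radial, for a unit vector $\nu$ and a symmetric matrix $B$ with $B\nu=0$,
\begin{equation}\label{trace}
\frac12\int J(\xi)\,U'_{i'}(s+\nu\cdot\xi)\,(\xi\cdot B\xi)\d\xi=q_i(s)\,{\rm tr}\,B\ .
\end{equation}
If $\phi$ is smooth on $B_1(x)$, then $|\nabla\phi|=1$ and $D^2\phi\,\nabla\phi=0$. So Taylor's formula gives, at $x$,
\begin{equation}\label{taylor}
\E(U(\phi))=-\Delta\phi\;q(\phi)+O\Big(\sup_{B_1(x)}\big(|D^2\phi|^2+|D^3\phi|\big)\Big)\ .
\end{equation}

Because $q$ vanishes at infinity, we modify the tails of the barriers. Fix $L\ge2$ with $U(2-L)\le a+\ep_0/2$ and $U(L-2)\ge b-\ep_0/2$, and let $M=2|b-a|+\|U'\|_\infty+1$. Let $W(s,x)$ be continuous, with $\|W(\cdot,x)-U\|_{C^1(\R)}\le\ep_1$ for all $x$. Until Section \ref{cone} we only need $W=U$. With $\bar s=\max\{-L,\min\{s,L\}\}$, put
$$W^\pm(s,x)=W(\bar s,x)\pm M\min\{1,(\pm s-L)^+\}\ ,$$
$$w_A(x)=W(\phi_A(x),x)\ ,\qquad w_A^\pm(x)=W^\pm(\phi_A(x),x)\ .$$
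Fix $\ep_1<\ep_0/2$ small. Then $\partial_sW\ge c$ for $|s|\le L+1$, the functions $W^\pm$ are nondecreasing in $s$, and $W^-\le W\le W^+$. Moreover,
$$W^+\ge a+c\ \text{ always},\qquad W^+<a+\ep_0\ \text{ for }s\le2-L\ ,\qquad W^+>b\ \text{ for }s\ge L+1\ .$$
The value $w_A^\pm(x)$ depends only on $A\cap B_{L+1}(x)$, and is nondecreasing in this set.

If $u\le w^+$ and $u_i(x_0)=w_i^+(x_0)$ for some $i$, we call $x_0$ a {\it contact point}. Then $\phi(x_0)\le L+1$. If $u$ is a solution, (\ref{decay}) shows that $x_0$ is within a bounded distance of a point outside $P^-$. Provided $u\le w^+$ on a large ball about $x_0$, we have $\phi>-L$ at that point. Thus {\it contact points of solutions lie within a bounded distance of $\partial A$ and of $\R^d\setminus P^-$}. Everything said in this section about $w^+$ has a counterpart for $w^-$, with the inequalities reversed.

\begin{lm}\label{contact}
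There is a $K$ with the following property. Let $0<\eta<1/2$ and $\ell\ge K|\ln\eta|$. Let $u$ be a profile. Suppose that on $B_\ell(x_0)$ we have $u\le w^+$ and $\E(w)\ge-\eta$, and that $u\le w+\eta$ at those points of this ball where $\E(u)\ne0$.

{\rm (i)} Then $u\le w+C\eta$ on $B_{\ell/2}(x_0)$.

{\rm (ii)} If also $u$ is a solution, $|\E(w)|\le\eta$ on $B_\ell(x_0)$, and $x_0$ is a contact point, then $|u-w|\le C_T\eta$ on $B_T(x_0)$ whenever $\ell$ is large enough in terms of $T$.
\end{lm}

\pf Where $|\phi|\le L$ we have $u\le w$. At every other point of $B_{\ell-2}(x_0)$, Lemma \ref{tail} applies. By iteration, $u-w\le C\eta+C\theta^{\ell/4}$ on $B_{\ell/2}(x_0)$, which gives (i).

For (ii), let $h=w-u+C\eta\ge0$. Subtracting the equations gives
$$J*h_{j'}\le C(h_j+\eta)\ ,\qquad h_j\le C(J*h_{j'}+\eta)\ .$$
One component of $h(x_0)$ is at most $C\eta$. All sufficiently high convolution powers of $J$ are bounded away from zero on $B_{T+1}$. Iterating the first inequality therefore bounds the integral of $|h|$ over $B_{T+1}(x_0)$ by $C_T\eta$. The second then gives the pointwise bound. \qed

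\begin{cl}\label{nocontact}
There is no sequence of profiles $u$, barriers $w$, contact points $x_0$ and numbers $\kappa\downarrow0$ such that $\phi(x_0)$ is bounded, $\E(u)(x_0)=0$, and, uniformly on the ball of radius $2K|\ln\kappa|$ about $x_0$,
$$u\le w^+\ ,\qquad \E(w)=\kappa\,q(\phi)+o(\kappa)\ ,\qquad u\le w+o(\kappa)\ \text{ wherever }\E(u)\ne0\ .$$
\end{cl}

\pf Apply Lemma \ref{contact}(i) with $\kappa^2\le\eta=o(\kappa)$. In the component of contact, $u_i(x_0)\ge w_i(x_0)$. So $\E_i(w)(x_0)\le J*(u-w)_{i'}(x_0)\le C\eta$. This is impossible, since $q_i(\phi(x_0))\ge c$. \qed

\section{For $d\le8$, monotone fronts are planar}

For $x\in\Sigma$, let the {\it flatness} $\omega(x,R)\le1$ be the least $\delta\ge0$ such that, for some unit vector $\nu=\nu(x,R)$,
$$\{y\in B_R(x)\ :\ \pm\nu\cdot(y-x)>\delta R\}\subset P^\pm\ .$$
Since the phases are disjoint,
\begin{equation}\label{normals}
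|\nu(x,R)-\nu(y,S)|\le C\,\frac SR\,\big(\omega(x,R)+\omega(y,S)\big)\qquad\text{if }B_R(x)\subset B_S(y)\ .
\end{equation}
Let $\omega^*(R)=\sup\{\omega(x,S):x\in\Sigma,\ S\ge R\}$.

\begin{lm}\label{flat}
Let $u$ be a ground state. Suppose that $u(S_j\,\cdot)\to\chi_A$ for some $S_j\to\infty$, where $A$ is a half space with $0\in\partial A$. Then $\omega^*(R)\le CR^{-1/2}$, with $C$ depending on $u$.
\end{lm}

\pf We first show that $\omega^*(R)\to0$. If not, $\omega(x_k,R_k)>\delta$ with $R_k\to\infty$ and $0<\delta<\delta_0$. For each $k$, Theorem \ref{blow} gives an $S=S_{j(k)}>R_k$ with $\omega(x_k,S)\le1/k$. Increasing $R_k$, we may assume that $\omega(x_k,R)\le\delta$ for $2R_k\le R\le S$. Since $R\,\omega(x,R)$ is nondecreasing in $R$, we have $S/R_k\ge k\delta$. The limit of $u(x_k+R_k\,\cdot)$ is then given by a minimal set whose boundary contains $0$ and is $\delta$-flat in every $B_t$, $t\ge2$. This set is a half space, which contradicts $\omega(x_k,R_k)>\delta$.

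Now suppose that $R^{1/2}\omega^*(R)$ is unbounded. Choose $T_k\to\infty$ with
$$\sup_{R\le T_k}R^{1/2}\omega^*(R)\le2\,T_k^{1/2}\omega^*(T_k)\to\infty\ .$$
Then choose $x_k\in\Sigma$ and $R_k\ge T_k$ with $\omega_k:=\omega(x_k,R_k)\ge\frac12\omega^*(T_k)$. We have $\omega_k\to0$, $\omega_kR_k^{1/2}\to\infty$, and
\begin{equation}\label{allscales}
\omega(x,tR_k)\le4\,\omega_k\max\{1,t^{-1/2}\}\qquad\text{for all }x\in\Sigma\text{ and }t>0\ .
\end{equation}
Choose coordinates in which $x_k=0$ and $\nu(0,R_k)=e_d$. Summing (\ref{normals}) over dyadic scales, we find for $T\ge1$, $x\in\Sigma\cap B_{TR_k}$ and $t\le4T$,
$$|\nu(0,TR_k)-e_d|\le C\omega_kT^{1/2}\ ,\qquad|\nu(x,tR_k)-e_d|\le C_T\,\omega_kt^{-1/2}\ .$$
Hence, for $x,y\in\Sigma\cap B_{TR_k}$,
$$|x_d|\le C\omega_kR_kT^{3/2}\ ,\qquad|x_d-y_d|\le C_T\,\omega_kR_k\big(|x-y|/R_k\big)^{1/2}\ .$$
For large $k$, each vertical segment $\{x'\}\times[-R_k,R_k]$ with $|x'|\le TR_k$ runs from $P^-$ to $P^+$, and so meets $\Sigma$. Therefore the sets
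$$\{(x'/R_k,\ x_d/(\omega_kR_k))\ :\ x\in\Sigma,\ |x_d|\le R_k\}$$
converge, locally uniformly in $x'/R_k$, to the graph of a continuous function $h$ on $\R^{d-1}$. We have $h(0)=0$ and $|h(\xi)|\le C(1+|\xi|)^{3/2}$. The phase $P^+$ lies above the graph, and $P^-$ lies below.

We claim that $h$ is harmonic. Suppose that a quadratic polynomial $\Pi$ with $\Delta\Pi>0$ touches $h$ strictly from below at $\xi_0$ in $\{|\xi-\xi_0|\le\varrho\}$. Consider
$$A_t=\{x_d>\omega_kR_k(\Pi(x'/R_k)+t)\}\ ,\qquad Z=\{|x'/R_k-\xi_0|\le\varrho,\ |x_d|\le R_k/2\}\ .$$
Fix a small $\delta>0$, and recall that $\omega_kR_k\to\infty$. By (\ref{decay}), for large $k$ the inequality $u<w^+_{A_t}$ holds in $Z$ when $t=-\delta$. For all $|t|\le\delta$ it holds in the part of $Z$ within $cR_k$ of $\partial Z$. It fails somewhere in $Z$ when $t=\delta$. So there is a first contact point, at distance at least $cR_k$ from $\partial Z$. On the ball of radius $R_k^{1/2}$ about this point, (\ref{taylor}) gives
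$$\E(w_{A_t})=\kappa\,q(\phi)+o(\kappa)\ ,\qquad\kappa=\frac{\omega_k}{R_k}\,\Delta\Pi\ge R_k^{-3/2}\ .$$
This contradicts Corollary \ref{nocontact}. Using $w^-$ in the same way, we see that $h$ is harmonic in the viscosity sense, and hence harmonic.

By Liouville's theorem, $h$ is linear. But then $\omega(0,R_k)=o(\omega_k)$, which is absurd. \qed

\begin{lm}\label{slide}
Let $u$ be a solution with $\Sigma\ne\emptyset$. Suppose that for some unit vector $\nu$ and some $C$,
\begin{equation}\label{parab}
x\in\Sigma\ ,\quad\pm\nu\cdot(y-x)>C(1+|y-x|^{1/2})\quad\Longrightarrow\quad y\in P^\pm\ .
\end{equation}
Then $u(x)=U(\nu\cdot x-s_0)$ for some $s_0$.
\end{lm}

\pf Fix a unit vector $e$ with $e\cdot\nu>0$, and let $u^t=u(\cdot+te)$. If $x_1\notin P^-$ and $x_2\notin P^+$, the segment $[x_1,x_2]$ meets $\Sigma$. So (\ref{parab}) gives $\nu\cdot(x_2-x_1)\le2C(1+|x_2-x_1|^{1/2})$. Hence, for large $t$ and every $x$, either $B_1(x)\subset P^-$ or $B_1(x+te)\subset P^+$. By Corollary \ref{comp}, $u\le u^t$.

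Let $t_*\ge0$ be least such that $u\le u^t$ for all $t\ge t_*$, and suppose that $t_*>0$. We claim that $u^{t_*}-u\ge c$ on the set $\{\dist(x,\Sigma)\le t_*+2\}$. If not, by the strong maximum principle, some translates $u(x_k+\cdot)$ with $x_k\in\Sigma$ converge to a solution with period $t_*e$. This is incompatible with (\ref{parab}). So $u\le u^t$ on this set for all $t$ slightly less than $t_*$. For $x$ outside it, $B_1(x)$ and $B_1(x+te)$ lie in the same phase. Corollary \ref{comp} now contradicts the choice of $t_*$.

Thus $e\cdot\nabla u\ge0$ whenever $e\cdot\nu>0$. So $u$ is a nondecreasing function of $\nu\cdot x$, and Lemma \ref{front} applies. \qed
\medskip

We can now prove the uniqueness theorem. It does not require (S).

\begin{theorem}\label{main}
A solution $u$ in $\R^d$ is planar in each of the following cases.

{\rm (i)} $u$ is a monotone front and $d\le8$.

{\rm (ii)} $u$ is a non constant ground state and $2\le d\le7$.

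{\rm (iii)} $u$ is a non constant ground state, $d\ge2$, and $P^-$ or $P^+$ contains a half space.

{\rm (iv)} The limits (\ref{limits}) hold uniformly in $x'$, and $d\ge1$.
\end{theorem}

\pf In case (iv), which includes (i) for $d=1$, (\ref{parab}) holds with $\nu=e_d$. In the other cases $u$ is a ground state with $\Sigma\ne\emptyset$. By Theorem \ref{blow}, passage to a tangent cone at infinity and a diagonal argument, some sequence $u(S_j\,\cdot)$ converges to $\chi_A$, where $A$ is a minimal cone with $0\in\partial A$. In cases (ii) and (iii), and in case (i) for $d\le7$, $A$ is a half space.

In case (i) with $d=8$, we have $A+te_d\subset A$ for $t>0$, and the classical argument for the Bernstein problem applies. The set $\partial A\cap S^7$ is a smooth compact minimal hypersurface of the sphere, and so is connected. On it, the component $\nu_d\ge0$ of the inner normal satisfies $\Delta\nu_d+|{\rm II}|^2\nu_d=0$, where ${\rm II}$ is the second fundamental form. So $\nu_d$ is constant. Either ${\rm II}=0$, or $\nu_d=0$ and $A$ is a cylinder over a minimal cone in $\R^7$. In both cases $A$ is a half space.

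By Lemma \ref{flat} and (\ref{normals}), there is a unit vector $\nu$ such that $|\nu(x,R)-\nu|\le CR^{-1/2}$ for all $x\in\Sigma$ and all $R$. This gives (\ref{parab}), and Lemma \ref{slide} applies. \qed
\medskip

We close this section with the physical dimension. As in \cite{fv}, we study the limits of $u$ in the direction of monotonicity.

\begin{theorem}\label{three}
Suppose that $\det D^2f<0$ at all critical points of $f$ in $[a,b]$ other than $a$ and $b$, as is the case for the binary fluid. Then every solution in $\R^3$ with $\partial_3u>0$ is planar.
\end{theorem}

\pf By (\ref{form}) with $h=\partial_3u$, we have $\LL_u\ge0$. The limits $u^\pm$ of $u$ as $x_3\to\pm\infty$ are solutions in $\R^2$ for the marginal kernel. Using long cutoffs in $x_3$, we see that $\LL_v\ge0$ on $L^2(\R^2)$ for $v=u^\pm$.

Let $h$ be a directional derivative of $v$, let $\hat h=(|h_1|,|h_2|)$, and let $\zeta$ be a logarithmic cutoff in the plane. As $\zeta\uparrow1$, (\ref{form}) gives
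$$0\le\langle\zeta\hat h,\LL_v\zeta\hat h\rangle\le\langle\zeta h,\LL_v\zeta h\rangle\to0\ .$$
By the Cauchy--Schwarz inequality for $\LL_v$, it follows that $\LL_v\hat h=0$. The strong maximum principle for $\hat h\pm h$ shows that $h>0$, $h<0$ or $h\equiv0$. Choosing a direction for which $h_1(0)=0$, we see that $v$ depends on one variable, and it is monotone in that variable. Its limits are critical points $p$ of $f$ with $\LL_p\ge0$, so they belong to $\{a,b\}$. Thus each of $u^\pm$ is a pure phase or is planar.

Let $u'$ be a minimizer in a closed ball $D$ with data $u$. Then $u^-<u'<u^+$ on $D$, by the strong maximum principle and, if $u^\pm$ is planar, by sliding it in from infinity. The proof of Lemma \ref{dir}(ii) now gives $u'=u$. So $u$ is a ground state, and Theorem \ref{main}(ii) applies. \qed

\section{For $d\ge8$, ground states need not be planar}\label{cone}

From now on we assume (S). Write $x=(y,z)$, with $y=(y',y'')\in\R^4\times\R^4$ and $z\in\R^{d-8}$, and put
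$$r=|y|\ ,\qquad Q=|y'|^2-|y''|^2\ ,\qquad\rho=(|y''|-|y'|)/\sqrt2\ .$$
Thus $\rho$ is the signed distance to the Simons cone $\{Q=0\}$, positive in $\{Q<0\}$. We call $u$ {\it invariant} if it depends only on $|y'|$, $|y''|$ and $z$. The equation and the free energy are preserved by the map $u\mapsto u^*$, where
$$u^*(y',y'',z)=\iota\,u(y'',y',-z)\ .$$
By uniqueness, we may translate $U$ so that $U(-s)=\iota U(s)$. We call functions with this property {\it odd}.

\subsection{Barriers near the Simons cone}

Our barriers will come as close as $r^{-5/2}$ to the cone, and then (\ref{taylor}) is not accurate enough. We first correct the profile.

\begin{lm}\label{corr}
There are odd Schwartz functions $V_2,V_3,V_4$ such that $W(s,r)=U(s)+\sum_{j=2}^4r^{-j}V_j(s)$ and $w_0=W(\rho,r)$ satisfy $\E(w_0)=O(r^{-5})$ as $r\to\infty$.
\end{lm}

\pf Consider $\LL=\LL_U$ on $L^2(\R;\R^2)$. If we delete from the kernel $\bar J(s-t)$ the Hilbert--Schmidt part where $|s|\le L$ or $|t|\le L$, the remaining operator is strictly positive, by the choice of $\ep_0$. So $\LL$ is Fredholm. By (\ref{form}) with $h=U'$, which extends to $k\in L^2$, its null space is spanned by $U'$. An odd Schwartz function $k$ is orthogonal to $U'$, so $\LL V=k$ has an odd solution in $L^2$. The equation shows that $V$ is bounded, and then that it has bounded derivatives of all orders. As in Lemma \ref{tail}, $|V(s)|\le\sup_{|t-s|\le2}(\theta|V(t)|+C|k(t)|)$ for $|s|\ge L$. So $V$ decays rapidly, and by interpolation it is a Schwartz function.

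For $|\rho|\ge r/4$ the assertion follows from rapid decay. For $|\rho|\le r/4$, rotate $y'$ and $y''$ onto fixed axes. Then, for $|\xi|\le1$, the increments $\rho(x+\xi)-\rho(x)$ and $r(x+\xi)-r(x)$ are smooth functions of $(1/r,\rho/r,\xi)$, up to $1/r=0$. Expand in $1/r$ and $\rho/r$. Powers of $\rho$ only multiply rapidly decaying functions, and so
$$\E(w_0)=\sum_{j=1}^4r^{-j}k_j(\rho)+O(r^{-5})$$
with Schwartz functions $k_j$. They are odd, because $w_0^*=w_0$. Since $\Delta\rho=O(|\rho|/r^2)$, (\ref{taylor}) gives $k_1=0$. For $j\ge2$, $k_j$ is the sum of $\LL V_j$ and a function determined by $U$ and the $V_l$ with $l<j$. We solve $k_j=0$ successively. \qed
\medskip

From now on, $w_A$ and $w_A^\pm$ are formed with this $W$. To meet the requirement of Section \ref{bent}, we replace $r$ in $W$ by $\max\{r,r_1\}$, with $r_1$ large and fixed. Let $g$ be the truncation of $w_0$ to $[a,b]$. It is invariant, and $g^*=g$. Comparing $w_0$ with $a$ and $b$ by Lemma \ref{tail}, we get
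\begin{equation}\label{gw}
g=w_0+O(r^{-5})\ .
\end{equation}

All of our barriers come from sets $A=\{Q<\psi(r,z)\}$. In each family that we use, $\partial_r(\psi/r^2)\ne0$ wherever $|\psi|=r^2$. Hence $\partial A$ is smooth, and $w_A^\pm$ depends continuously on the parameter of the family.

\begin{lm}\label{resid}
Consider a sequence of sets $A=\{Q<\psi\}$ and of points $x_0$ at bounded distance from $\partial A$, with $r=r(x_0)\to\infty$. In each of the following cases,
$$\E(w_A)=\HH\,q(\phi_A)+o(\gamma/r)\qquad\text{uniformly on }B_{\sqrt r}(x_0)\ .$$

{\rm (i)} On $B_{r/10}(x_0)$ we have $|D^j\psi|\le C_j\gamma r^{2-j}$ for all $j\ge0$, where $\gamma\to0$ and $\gamma r^4\to\infty$. Here
\begin{equation}\label{jacobi}
\HH=-\frac1{2r^3}\,(\partial_r^2+\Delta_z)(r^2\psi)\,(x_0)\ .
\end{equation}

{\rm (ii)} On $B_{r/10}(x_0)$ we have $\psi=\Lambda|y|^{-3/2}(1+k)$, where $\Lambda\ge1$ is a number and $r^jD^jk\to0$ for all $j\ge0$. Here $\gamma=\Lambda r^{-7/2}$, and $\HH$ is a number with $c\gamma/r\le\HH\le C\gamma/r$.
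\end{lm}

\pf (i) After rescaling by $r$, the surface $\partial A$ is a perturbation of size $O(\gamma)$, in every $C^j$, of a smooth piece of the cone. Hence $|D^j(\phi-\rho)|\le C\gamma r^{1-j}$ on $B_{cr}(x_0)$ for $j\le3$. Given $x$ with $|x-x_0|\le\sqrt r$, let
$$\tilde x=x+(\phi(x)-\rho(x))\nabla\rho(x)\ .$$
Then $\rho(\tilde x)=\phi(x)$ and $|\tilde x-x|\le C\gamma r$. Choose a rotation ${\mathcal R}=I+O(\gamma)$ that takes $\nu=\nabla\rho(\tilde x)$ to $\nabla\phi(x)$. For $|\xi|\le1$,
$$\phi(x+{\mathcal R}\xi)=\rho(\tilde x+\xi)+\tfrac12\,\xi\cdot B\xi+O(\gamma r^{-2})\ ,\qquad B={\mathcal R}^TD^2\phi(x){\mathcal R}-D^2\rho(\tilde x)\ ,$$
where $B=O(\gamma/r)$ and $B\nu=0$. Since $\partial_rW=O(r^{-3})$ and $\partial_sW=U'+O(r^{-2})$,
$$w_A(x+{\mathcal R}\xi)=w_0(\tilde x+\xi)+\tfrac12\,U'(\phi(x)+\nu\cdot\xi)\,(\xi\cdot B\xi)+O(\gamma r^{-2})\ .$$
By (\ref{trace}) and Lemma \ref{corr},
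$$\E(w_A)(x)=-q(\phi(x))\,{\rm tr}\,B+O(\gamma r^{-2}+r^{-5})\ .$$
As a function of $x$, ${\rm tr}\,B=\Delta\phi(x)-\Delta\rho(\tilde x)$ has gradient $O(\gamma r^{-2})$. So it suffices to evaluate it at the point of $\partial A$ nearest to $x_0$. There $\Delta\rho(\tilde x)=0$ and, with $G=Q-\psi$,
\begin{equation}\label{mc}
-\Delta\phi=|\nabla G|^{-3}\big(|\nabla G|^2\Delta G-\nabla G\cdot D^2G\,\nabla G\big)\ .
\end{equation}
We have $|\nabla Q|=2r$, $\Delta Q=0$, $D^2Q\,\nabla Q=4(y,0)$, and $Q=\psi$ on $\partial A$. Up to an error $O(\gamma^2r^2)$, the expression in parentheses is therefore
$$-4r^2\Big(\psi_{rr}+\frac7r\psi_r+\Delta_z\psi\Big)-8\psi+12r\psi_r=-4(\partial_r^2+\Delta_z)(r^2\psi)\ .$$
This proves (i).

(ii) If $\gamma\to0$, then (i) applies and gives $\HH=(1+o(1))\gamma/(8r)$. Otherwise we may assume that $\gamma\to\gamma_0\in(0,1]$. Then $\partial A/r$ converges smoothly, near $x_0/r$, to $\{Q=\gamma_0|y|^{-3/2}\}$. For this surface, the value of (\ref{mc}) at $|y|=1$ is
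$$\gamma_0\Big(1+\frac{825}8\gamma_0^2\Big)\Big(4+\frac{33}4\gamma_0^2\Big)^{-3/2}>0\ .$$
Since $W=U+O(r^{-2})$, the assertion follows from (\ref{taylor}). \qed

\subsection{Construction of the ground states}

Let $D_R=\{r\le R,\ |z|\le R^4\}$.

\begin{lm}\label{trap}
There is a $\lambda_0$ with the following property. Let $u$ be a profile that satisfies (\ref{el}) in $D_R$ and equals $g$ on $\{r>R,\ |z|\le R^4\}$. Then, for all $\lambda\ge\lambda_0$,
$$u\le w^+_{A_\lambda}\ \text{ in }D_R\ ,\qquad\text{where }A_\lambda=\{Q<\lambda^{7/2}r^{-3/2}(1+|z|^2/R^4)\}\ .$$
\end{lm}

\pf Since $A_\lambda\supset\{r<\lambda\}$, the inequality is strict for $\lambda\ge R+L+1$. If the lemma fails, then by decreasing $\lambda$ we obtain a sequence of first contact points $x_0\in D_R$ with $\lambda\to\infty$. Since $\phi(x_0)\le L+1$, we have $r=r(x_0)\to\infty$ and $|z(x_0)|\le CR^{15/4}$. So $u=g$ on $B_{\sqrt r}(x_0)\setminus D_R$. As $\rho\le\phi$, we have $g\le w^+$, and thus $u\le w^+$ on the whole ball.

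If $\phi(x_0)\to-\infty$, then $u\le a+\ep_0$ and $g\le a+o(1)$ on larger and larger balls about $x_0$. Lemma \ref{tail} then gives $u(x_0)\to a$, which is impossible. So $\phi(x_0)$ is bounded, and Lemma \ref{resid}(ii) applies.

Since $U'>0$ and the $V_j'$ vanish at infinity, $\partial_sW\ge-o(r^{-2})$ uniformly in $s$. Together with $0\le\phi-\rho\le C\gamma r$ and (\ref{gw}), this gives $g\le w+o(\gamma/r)$ on the ball. We have contradicted Corollary \ref{nocontact}. \qed

\begin{theorem}\label{eight}
Assume {\rm (S)}. For every $d\ge8$ there is a ground state in $\R^d$ that is neither constant nor planar.
\end{theorem}

\pf Let $u_R$ be a minimizer in $D_R$ with data $g$. As $R\to\infty$, a subsequence converges locally uniformly to a ground state $u$. Lemma \ref{trap} applies to both $u_R$ and $u_R^*$. Hence, for some $C$,
$$\{Q\ge r^2/2,\ r\ge C\}\subset P^-\ ,\qquad\{Q\le-r^2/2,\ r\ge C\}\subset P^+\ .$$
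Both sets on the left are symmetric about the origin, whereas the phases of a planar front are disjoint half spaces. \qed

\section{For $d\ge9$, monotone fronts need not be planar}

Let $d=9$, so that $z=x_9$. We shall construct a ground state that is monotone in $z$, and we must prove that it tends to $b$ as $z\to\infty$. The first step is to show that any non constant limit would follow the cone very closely.

\subsection{Decay towards the cone}

\begin{lm}\label{rate}
Let $v$ be a non constant invariant ground state that is independent of $z$. After exchanging $y'$ and $y''$ in $v$ if necessary, $v\le w^+_{A_0}$ for all large $r$, where $A_0=\{Q<r^{-0.95}\}$.
\end{lm}

\pf Every limit of $v(R\,\cdot)$ as $R\to\infty$ comes from an invariant minimal set in $\R^8$ whose boundary contains $0$. A cone $\{|y''|=k|y'|\}$ has zero mean curvature only if $k=1$. So the tangent cones of this set at $0$ and at infinity are bounded by the Simons cone. Their densities agree, and hence the set is $\{Q<0\}$ or $\{Q>0\}$. By Theorem \ref{blow}, $|Q|=o(r^2)$ on $\Sigma$. After the exchange, for each $\ep>0$ there is an $r_\ep$ with
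\begin{equation}\label{asy}
\{\pm Q\ge\ep r^2,\ r\ge r_\ep\}\subset P^\mp\ .
\end{equation}

Suppose that the conclusion fails at a sequence of radii $R\to\infty$. We shall find a shell in which the whole front is displaced from the cone, and then use a lower barrier to carry the displacement inwards, in contradiction with (\ref{asy}).

\medskip
{\it Step 1: A contact from above.} Consider the sets
$$\{Q/r^2<\Lambda(1+R^3/r^3)\}\ ,\qquad\tfrac13R^{-2.95}\le\Lambda\le\tfrac12\ .$$
By (\ref{asy}) and (\ref{decay}), the inequality $v<w^+$ holds everywhere for $\Lambda=\frac12$, and it holds for large $r$ uniformly in $\Lambda$. By assumption, it fails for the least $\Lambda$. Since $v$ is independent of $z$, there is a first contact point $x_*$. Let $A$, $\phi$ and $w$ belong to the corresponding $\Lambda$, and put $r_*=r(x_*)$ and $\gamma_*=\Lambda(1+R^3/r_*^3)$.

On $\partial A$ we have $r^3\ge\Lambda R^3\to\infty$. The point $x_*$ is within a bounded distance of $\partial A$ and of the complement of $P^-$. Using (\ref{asy}), we obtain
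\begin{equation}\label{star}
r_*\to\infty\ ,\qquad\gamma_*\to0\ ,\qquad\gamma_*\ge\tfrac13r_*^{-2.95}\ .
\end{equation}
By Lemma \ref{resid}(i) near $\partial A$, and by rapid decay away from it, $|\E(w)|\le\eta:=C\gamma_*/r_*$ for $r_*/2\le r\le2r_*$. By Lemma \ref{contact}(i), $v\le w+C\eta$ on the shell $S=\{|r-r_*|\le\sqrt{r_*}\}$.

\medskip
{\it Step 2: A single sheet.} Let $x_k\in\partial A\cap S$ stay within a bounded distance of $\Sigma$. We claim that, along a subsequence, there is a $t_0$ such that
\begin{equation}\label{sheet}
v-U(\phi-t_0)\to0\quad\text{uniformly on }\{|r-r(x_k)|\le T\}\ ,\text{ for every }T\ .
\end{equation}
The limit of $v(x_k+\cdot)$ is a non constant ground state. Since $v\le w^+$, its phase $P^-$ contains a half space with outer normal $\lim\nabla\phi(x_k)$. By Theorem \ref{main}(iii) it is planar, with this normal. By invariance, this gives (\ref{sheet}) along sequences of points where $\phi$ is bounded. Where $|\phi|\ge cr_*$, (\ref{sheet}) follows from (\ref{asy}).

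There remain points where $t_k=|\phi|\to\infty$ and $t_k=o(r_*)$. By invariance, we may take them at distance $(1+o(1))t_k$ from $x_k$. The limit of $v(x_k+t_k\,\cdot)$ is given by a minimal set whose boundary contains $0$. This set lies in the half space $\lim(A-x_k)/t_k$, and so equals it. Theorem \ref{blow} and (\ref{decay}) complete the proof of (\ref{sheet}).

\medskip
{\it Step 3: The contact spreads.} We claim that for each small $\ep>0$,
\begin{equation}\label{spread}
|w-v|\le C_\ep\,\eta\,e^{\ep|r-r_*|}\qquad\text{on }S\ .
\end{equation}
Suppose not, and let $x_k$ maximize $|w-v|e^{-\ep|r-r_*|}$ over $S$. Put $m_k=|w-v|(x_k)$ and $d_k=|r(x_k)-r_*|$. Then $\eta e^{\ep d_k}=o(m_k)$, and so $d_k=O(\ln r_*)$.

First, $w-v\to0$ uniformly on each shell $\{|r-r(x_k)|\le T\}$. If $d_k$ is bounded, this follows from (\ref{sheet}), in which $t_0=0$ by Lemma \ref{contact}(ii). If $d_k\to\infty$, then $|w-v|\le Ce^{-\ep T}$ at the radius that is $T$ closer to $r_*$ than $r(x_k)$ is. Taking $T$ large shows that (\ref{sheet}) applies, and letting $T\to\infty$ shows that $t_0=0$.

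The functions $h_k=(w-v)/m_k$ satisfy $|h_k(x_k)|=1$ and $-o(1)\le h_k\le e^{\ep(|r-r_*|-d_k)}$ on $S$. If $|\phi(x_k)|\ge L$, Lemma \ref{tail} applied to $(w-v)^+$ gives $1\le\theta e^{2\ep}+o(1)$, which is false for small $\ep$. So $\phi(x_k)$ is bounded. By Lemma \ref{contact}(ii) and invariance, it follows that $d_k\to\infty$.

Near $x_k$ we have $\Phi_i''(w_i)h_{k,i}=J*h_{k,i'}+o(1)$. So, after rigid motions, the $h_k$ converge locally uniformly. By invariance, the limit $h$ depends only on two orthogonal coordinates, $\xi_1$ along $\nabla\phi$ and $\xi_2$ along $\pm\nabla r$. It satisfies
$$h\not\equiv0\ ,\qquad0\le h\le e^{\ep\xi_2}\ ,\qquad\Phi_i''(U_i(\xi_1))h_i=J*h_{i'}\ .$$
Multiply by $U_i'(\xi_1)\zeta(\xi_2)$, where $\zeta(t)=\ln(1+e^{-t})$, and integrate over the plane. All integrals converge, and since $\LL_UU'=0$, we get
$$\sum_i\int_{\R^2}h_i\,\big[J*(\zeta U_{i'}')-\zeta\,J*U_{i'}'\big]\d\xi_1\d\xi_2=0\ .$$
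The bracket is strictly positive, because $\zeta$ is strictly convex and $J$ is even in $\xi_2$. This contradiction proves (\ref{spread}). Taking $\ep<1/(18K)$, we conclude that eventually
\begin{equation}\label{lowerbd}
v\ge w-\gamma_*r_*^{-1/2}\qquad\text{on }S'=\{|r-r_*|\le9K\ln r_*\}\ .
\end{equation}

\medskip
{\it Step 4: A contact from below.} Let $\delta\to0$. For each $\delta$, choose $r_0\ge\delta^{-2}$ so that $\{Q\ge\delta^2r^2,\ r\ge r_0\}\subset P^-$. By (\ref{star}), we can then choose $r_*\ge8r_0$ from our sequence so that $\delta(r_*/r_0)^{-2.97}\le\gamma_*/4$. For $\Lambda\ge2$, let
$$A_\Lambda=\{Q/r^2<\delta(t^{-2.97}-\Lambda t^{-3.5})\}\ ,\qquad t=r/r_0\ .$$
Near $S'$, the set $A_\Lambda$ lies in $\{Q<\frac12\gamma_*r^2\}$, and so is at distance at least $c\gamma_*r_*$ from the complement of $A$. Hence, at each point of $S'$, either $w^-_{A_\Lambda}<a$ or $w\ge w^-_{A_\Lambda}+c\min\{1,\gamma_*r_*\}$. By (\ref{lowerbd}), $v>w^-_{A_\Lambda}$ on $S'$ for all $\Lambda\ge2$.

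For very large $\Lambda$, the set $A_\Lambda$ avoids $\{r\le2r_*\}$, and $v>w^-_{A_\Lambda}$ on $\{r\le r_*\}$. For $\Lambda=2$ this fails, because at $t=4$ the boundary of $A_2$ has $Q/r^2=\delta(4^{-2.97}-4^{-3})>\delta^2$, and so lies in $P^-$. Thus there is a first contact point, at a radius $r\le r_*-9K\ln r_*$.

Since $A_\Lambda\subset\{t\ge\delta\}$, we have $r\to\infty$. The contact point is within a bounded distance of $\partial A_\Lambda$ and of the complement of $P^+$. So (\ref{asy}) gives $\delta(t^{-2.97}-\Lambda t^{-3.5})\ge-o(1)$ there. Considering $t\ge1$ and $t\le1$ separately, we deduce that
$$\gamma:=\delta(t^{-2.97}+\Lambda t^{-3.5})\to0\ .$$
Also $\gamma\ge r^{-3}$, so Lemma \ref{resid}(i) applies. Since $r^{1.03}$ and $-r^{1/2}$ are both strictly convex, (\ref{jacobi}) gives $\HH\le-c\gamma/r\le-cr^{-4}$. The inequality $v\ge w^-_{A_\Lambda}$ holds on the ball of radius $9K\ln r$ about the contact point. This contradicts Corollary \ref{nocontact} for $w^-$. \qed

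\subsection{The limits as $z\to\pm\infty$}

\begin{lm}\label{liou}
There is an $r_2$ with the following property. Let $u=u^*$ be an invariant ground state in $\R^9$ that is nondecreasing in $z$. If $\Sigma$ contains a point $\bar x=(y',0,0)$ with $|y'|\ge r_2$, then $u$ is a monotone front.
\end{lm}

\pf The symmetries give $u=\iota u$ on $\{Q=0,\ z=0\}$. By monotonicity,
\begin{equation}\label{sign}
u_1+u_2\le0\qquad\text{on }\{Q=0,\ z\le0\}\ .
\end{equation}
The limit $v$ of $u$ as $z\to\infty$ is a ground state, and $v\not\equiv a$ because $u(0)=\iota u(0)$. If $v\equiv b$, then (\ref{limits}) follows from $u=u^*$. Otherwise $v$ is not constant, by (\ref{cacc}), and Lemma \ref{rate} applies. Exchanging $y'$ and $y''$ replaces $u(\bar x)$ by $\iota u(\bar x)$, and so preserves the hypotheses. Thus we may assume that $u\le v\le w^+_{A_0}$ for large $r$.

Fix a function $N(r,z)$ that is smooth, positive and homogeneous of degree one on $\{r\ge0\}\setminus\{0\}$, with $N=r+z$ for $z\ge-r/2$. For large $\lambda$, put
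$$\zeta=\lambda^2+N\ ,\qquad\psi_\lambda=\lambda^{7/2}r^{-3/2}(\zeta/\lambda^2)^{3/5}\ ,\qquad A_\lambda=\{Q<\psi_\lambda\}\ .$$
We claim that $u\le w^+_{A_\lambda}$ for all $\lambda\ge\lambda_1$, where $\lambda_1$ is independent of $u$. This puts $\bar x$ in $P^-$ once $r_2$ is large in terms of $\lambda_1$, which is the desired contradiction.

We have $\psi_\lambda\ge cr^{-3/2}|x|^{3/5}\ge cr^{-0.9}$. So $A_\lambda$ contains $A_0$ where $r$ is large, and contains all points where $r$ is bounded and $|z|$ is large. Hence $u\le w^+_{A_\lambda}$ outside a compact set that does not depend on $\lambda$. On this set, the inequality is strict for very large $\lambda$. If the claim fails, we therefore obtain a sequence of solutions $u$ and contact points $x_0$ with $\lambda\to\infty$, and with $u\le w^+_{A_\lambda}$ everywhere. Here $r=r(x_0)\to\infty$. Let $\gamma=\psi_\lambda(x_0)/r^2$ and $\vartheta=r/\zeta(x_0)$.

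If $\vartheta\to0$, Lemma \ref{resid}(ii) and Corollary \ref{nocontact} give a contradiction. So assume that $\vartheta\ge c$. Then $r\ge c\lambda^2$, and
$$\gamma r\le C\lambda^{2.3}r^{-1.9}\le C\lambda^{-3/2}\to0\ .$$
Lemma \ref{resid}(i) applies. If $z(x_0)\ge0$, then (\ref{jacobi}) gives
$$\HH=\frac\gamma{2r}\Big(\frac14-\frac35\vartheta+\frac{12}{25}\vartheta^2\Big)\ge\frac\gamma{32\,r}\ ,$$
which again contradicts Corollary \ref{nocontact}.

If $z(x_0)\le0$, we still have $|\E(w)|\le C\gamma/r$. Let $x_1$ be the point of $\{Q=0\}$ nearest to $x_0$. It is within a bounded distance of $x_0$, so Lemma \ref{contact}(ii) gives $|u-w|(x_1)\le C\gamma/r$. On the other hand, $\phi(x_1)=(\frac12+o(1))\gamma r$, and $W_1+W_2=0$ at $s=0$. So $(w_1+w_2)(x_1)\ge c\gamma r$. Hence $(u_1+u_2)(x_1)>0$, contradicting (\ref{sign}). \qed

\subsection{Construction of the fronts}

\begin{theorem}\label{nine}
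Assume {\rm (S)}. For every $d\ge9$ there is a monotone front in $\R^d$ that is not planar.
\end{theorem}

\pf It suffices to treat $d=9$. For larger $d$ we use the nine dimensional marginal of $J$, which satisfies the same hypotheses, and extend the front trivially.

Fix $\bar x=(y',0,0)$, with $|y'|\ge r_2$ and $|y'|$ large in terms of $\lambda_0$. For $0\le t\le1$, prescribe outside $D_R$ the data
$$a\ \text{ for }z<-R^4\ ,\qquad(1-t)g+t\,\frac{a+b}2\ \text{ for }|z|\le R^4\ ,\qquad b\ \text{ for }z>R^4\ .$$
By Lemma \ref{dir}(i), the solution $u_{R,t}$ in $D_R$ is unique and nondecreasing in $z$. By uniqueness, it is the minimizer, it is invariant, and it equals $u_{R,t}^*$. By uniqueness and equicontinuity, $u_{R,t}(\bar x)$ is continuous in $t$.

Let $s(t)$ be the sum of the two components of $u_{R,t}(\bar x)$. Note that $a_1+a_2=a_1-b_1<-8\ep_0$. For large $R$, Lemma \ref{trap} gives $s(0)\le a_1+a_2+2\ep_0<\frac12(a_1+a_2)$. For $t=1$ the data are radial in $y$, and so is the solution. Together with $u_{R,1}=u_{R,1}^*$, this gives $s(1)=0$. We may therefore choose $t=t(R)$ with $s(t)=\frac12(a_1+a_2)$.

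As $R\to\infty$, a subsequence converges locally uniformly to an invariant ground state $u=u^*$ that is nondecreasing in $z$, with
$$(u_1+u_2)(\bar x)=\tfrac12(a_1+a_2)\ ,\qquad(u_1+u_2)(0)=0\ .$$
The first equality shows that $\bar x\in\Sigma$. By Lemma \ref{liou}, $u$ is a monotone front. An invariant planar front depends on $z$ alone, and $u(\bar x)\ne u(0)$. So $u$ is not planar. \qed

\medskip
\noindent{\bf Remark:} In the single component case $\Phi_1=\Phi_2$, one may restrict all of the results to profiles $(m,m)$. Indeed, with $m_+=\max\{u_1,u_2\}$ and $m_-=\min\{u_1,u_2\}$, the rearrangement inequality for pairs of numbers gives
$$\G((m_+,m_+);\Omega)+\G((m_-,m_-);\Omega)\le2\,\G(u;\Omega)\ .$$
So scalar ground states are ground states in the sense used here, and minimizers with scalar data may be taken to be scalar. By uniqueness, $U$ and the $V_j$ have equal components, and hence so does $g$. The examples of Theorems \ref{eight} and \ref{nine} can then be taken to be scalar.

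\end{document}
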